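\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Uone}{\mathrm U(1)}
\newcommand{\Otwo}{\mathrm O(2)}
\newcommand{\slD}{\slashed D}
\newcommand{\slS}{\slashed S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
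\newcommand{\sP}{\mathscr P}
\newcommand{\sR}{\mathscr R}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\scN}{\mathsf N}
\newcommand{\rd}{\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\title{An existence theorem for Fueter sections and singular $\Z_2$ eigenspinors in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on every closed oriented Riemannian three--manifold, the non-linear Fueter operator associated with charge one $\SU(n)$ instantons has an eigenvalue in every sufficiently long interval. On rational homology spheres we construct a spectral flow for this operator, and we show that, for every metric, every sufficiently long interval contains the eigenvalue of a $\Z_2$ eigenspinor with non-empty singular set. For a generic metric this yields infinitely many branched eigenspinors.
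\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian three--manifold with a spin structure and spinor bundle $\slS$. Let $E$ be an $\SU(n)$--bundle with $n\geq2$, and set $W:=\Hom(E,\slS)$. The moment map $\mu\colon W\to T^*M$ is defined by
\[
  \ip{\mu(\Psi)}{a}=\tfrac12\ip{i\gamma(a)\Psi}{\Psi}.
\]
The quotient $\fM:=\mu^{-1}(0)/\Uone$ is a bundle of hyperk\"ahler cones. Its fibre is the moduli space of centred framed charge one $\SU(n)$ instantons on $\R^4$, together with a vertex. A connection $B$ on $E$ determines a non-linear Dirac operator $\fF_B$ on sections of $\fM$, the \emph{Fueter operator}. Haydys and Walpuski \cite{HW} proved that the solutions of $\fF_B\fI=0$ account for the non-compactness of the Seiberg--Witten equation with $n$ spinors.

Since $\fF_B$ is homogeneous and has index zero, solutions of $\fF_B\fI=0$ are expected only for special parameters. For a \emph{given} metric and connection the natural existence problem is the eigenvalue problem
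\begin{equation}\label{Eq_Fueter}
  \fF_B\fI=m\fI,\qquad m\in\R.
\end{equation}
Donaldson and Segal \cite[Section 6]{DS} proposed a spectral flow for such non-linear operators as an ingredient in counting $\mathrm G_2$--instantons; see also \cite{Hay}. The difficulty is that $\fI$ can hit the vertex along a set which is itself unknown and need not be smooth.

\begin{definition}
A \emph{Fueter eigensection} with \emph{eigenvalue} $m$ is a non-zero section $\fI$ of $\fM$ of class $W^{1,2}$ which satisfies \eqref{Eq_Fueter} almost everywhere. It is \emph{singular} if $Z:=\fI^{-1}(0)$ is non-empty.
\end{definition}

Every eigensection is H\"older continuous and is smooth outside $Z$, and $Z$ is nowhere-dense (Proposition~\ref{Prop_Regularity} and Corollary~\ref{Cor_NowhereDense}). Over $M\setminus Z$ it lifts to a Hermitian line bundle $L$, a connection $A$ on $L$ and a section $\Psi$ of $W\otimes L$ with
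\[
  \slD_{A\otimes B}\Psi=m\Psi\quad\text{and}\quad\mu(\Psi)=0.
\]
For $m=0$ this is the limiting equation of \cite{HW}.

\begin{theorem}\label{Thm_A}
For every connection $B$ on $E$ there is a $\kappa>0$ such that every closed interval of length $\kappa$ contains an eigenvalue of $\fF_B$.
\end{theorem}

If $n=2$, then $W=V\otimes\bC$ for a real Clifford module $V$ of rank four, and $\fM=V/\pm1$. An eigensection is then a \emph{$\Z_2$ eigenspinor}: a solution of $\slD_B\phi=m\phi$ with values in $V\otimes\fl$, where $\fl$ is a Euclidean line bundle over $M\setminus Z$. We call it \emph{branched} if $\fl$ does not extend to $M$. If $B$ is the product connection, then $V=\slS$ and $\slD_B$ is the Dirac operator of $M$.

For $n=2$ Theorem~\ref{Thm_A} already follows from the existence of ordinary eigenspinors, and the real question is whether there are any others. Our main result is that there are.

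\begin{theorem}\label{Thm_B}
Suppose that $b_1(M)=0$.
\begin{itemize}
\item For every Riemannian metric there is a $\kappa>0$ such that every closed interval of length $3\kappa$ contains the eigenvalue of a singular $\Z_2$ eigenspinor of the Dirac operator. If some open subset of $M$ is $2$--bi-Lipschitz diffeomorphic to a Euclidean ball of radius $r$, then one can take $\kappa=c/r$ with an absolute constant $c$.
\item For a generic metric, all of these eigenspinors with non-zero eigenvalue are branched. In particular, there are infinitely many branched $\Z_2$ eigenspinors.
\end{itemize}
\end{theorem}

\begin{remark}
Doan and Walpuski \cite{DW21} used wall-crossing to show that singular $\Z_2$ harmonic spinors exist for some metric and some connection if $b_1(M)>1$. Further examples come from symmetry and from gluing; see, e.g., \cite{TW,HP}. Their deformation theory is studied in \cite{Par}. In these constructions the metric is chosen along with the spinor. As far as I know, no existence theorem was available in dimension three for an arbitrary or a generic metric, either for singular $\Z_2$ eigenspinors or for \eqref{Eq_Fueter} with $n\geq3$ and arbitrary $B$. In dimension four, Nguyen and Thakar \cite{NT} obtain singular Fueter sections under a topological hypothesis, by finite-dimensional approximation of the Seiberg--Witten equation with multiple spinors.
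\end{remark}

The proof of Theorem~\ref{Thm_B} rests on an equivariant refinement of the following non-linear spectral flow. Let $\sP:=\mathscr A(E)\times\R$ be the space of parameters $p=(B,m)$, and let $\sW\subset\sP$ be the closed subset on which \eqref{Eq_Fueter} has a non-zero solution. Set $\slD_p:=\slD_B-m$. We write $p<p'$ if the endomorphism $\slD_p-\slD_{p'}$ is positive definite at every point. A gauge transformation $u$ of $E$ acts by $u\cdot(B,m)=(u\cdot B,m)$. Since $E$ is trivial, $u$ has a degree $\deg u\in H^3(M;\Z)=\Z$; its sign is fixed in Proposition~\ref{Prop_Gauge}.

\begin{theorem}\label{Thm_C}
If $b_1(M)=0$, then there is a locally constant function $\fh\colon\sP\setminus\sW\to\Z$ such that
\[
  \fh(p)\leq\fh(p')\ \text{ if }p<p',\qquad\text{and}\qquad\fh(u\cdot p)=\fh(p)+\deg u.
\]
\end{theorem}

The difference $\fh(B,m')-\fh(B,m)$ is a homological count of the eigenvalues of $\fF_B$ between $m$ and $m'$. Its definition requires neither transversality nor any regularity of $Z$.

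\begin{remark}
We do not prove that the spectrum of $\fF_B$ is discrete, nor that $\sW$ has codimension one as expected in \cite{HW}. The hypothesis $b_1(M)=0$ is needed for the Conley index theory in Section~\ref{Sec_Flow}. The cases $b_1(M)>0$ of Theorems~\ref{Thm_B} and~\ref{Thm_C} are left open.
\end{remark}

\paragraph{Outline of the proofs}
If $p\notin\sW$, then the gradient of the Chern--Simons--Dirac functional controls the spinor. A gauge transformation of degree one shifts the spectrum of $\slD_B$ by one step, and its effect is dominated by a bounded increase of $m$. This is the idea behind the linear eigenvalue bounds of Vafa and Witten \cite{VW,Ati}. A long gap in the spectrum of $\fF_B$ would therefore produce a Seiberg--Witten equation on $S^1\times M$ with positive index and an a priori bound. The Borsuk--Ulam theorem rules this out, which proves Theorem~\ref{Thm_A}.

If $b_1(M)=0$, then the Conley index of the gradient flow assigns to each $p\notin\sW$ an ideal in equivariant cohomology. This gives Theorem~\ref{Thm_C}. For $n=2$ the symmetry group is $\Otwo$. We show that, in the absence of singular eigenspinors, all large solutions of the Seiberg--Witten equation are real. This determines how the ideal changes as $m$ crosses an eigenvalue, and a comparison with a gauge transformation then forces the eigenvalue to be simple. However, the eigenspaces of the Dirac operator are quaternionic.

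\paragraph{Conventions}
Inner products are real, $\|\cdot\|$ is the $L^2$--norm on $M$, and $\Delta=\rd^*\rd$. In an oriented orthonormal frame $\gamma_j:=\gamma(e_j)$ satisfies $\gamma_1\gamma_2=\gamma_3$. The constants implicit in $\lesssim$ and $O(\cdot)$ are uniform as long as $p$ stays in a compact set. Radii are at most $r_0\ll1$. Cohomology means \v Cech cohomology with coefficients in $\Z_2$.

\section{A priori estimates}

For $p\in\sP$, $a\in\Omega^1(M,\R)$ and $\Psi\in\Gamma(W)$ set
\[
  \sL_p(a,\Psi):=\frac12\int_M\ip{(\slD_p+i\gamma(a))\Psi}{\Psi}-\frac12\int_Ma\wedge\rd a.
\]
The $L^2$--gradient of this functional is
\[
  \nabla\sL_p=\bigl(\mu(\Psi)-*\rd a,\ (\slD_p+i\gamma(a))\Psi\bigr).
\]
Its critical points solve the Seiberg--Witten equation with $n$ spinors and mass $m$:
\begin{equation}\label{Eq_SW}
  (\slD_B+i\gamma(a))\Psi=m\Psi\quad\text{and}\quad *\rd a=\mu(\Psi).
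\end{equation}
With $\nabla_a:=\nabla_B+ia$ the Weitzenb\"ock formula reads
\begin{equation}\label{Eq_Weitzenbock}
  (\slD_B+i\gamma(a))^2=\nabla_a^*\nabla_a+i\gamma(*\rd a)+\sR,
\end{equation}
where $\sR$ is determined by the scalar curvature and $F_B$. Therefore
\begin{multline}\label{Eq_Energy}
  \|(\slD_B+i\gamma(a))\Psi\|^2+\|\mu(\Psi)-*\rd a\|^2\\
  =\|\nabla_a\Psi\|^2+\|\rd a\|^2+\|\mu(\Psi)\|^2+\int_M\ip{\sR\Psi}{\Psi}.
\end{multline}

We need a variant of the compactness theorem of \cite{HW} which applies to approximate solutions. The notation for sections of $W/\Uone$ is explained in Appendix~\ref{App}.

\begin{prop}\label{Prop_Convergence}
Suppose that $p_i\to p=(B,m)$, $\|\Psi_i\|\to\infty$ and
\[
  \|\nabla\sL_{p_i}(a_i,\Psi_i)\|=o(\|\Psi_i\|).
\]
Set $\hat\Psi_i:=\Psi_i/\|\Psi_i\|$. Along a subsequence, $[\hat\Psi_i]$ converges in $W^{1,2}$ to an eigensection $\fI$ of $\fF_B$ with eigenvalue $m$. Moreover, $|\nabla_{a_i}\hat\Psi_i|^2\to|\nabla\fI|^2$ in $L^1$, and $\|\rd a_i\|+\|\mu(\Psi_i)\|=o(\|\Psi_i\|)$.
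\end{prop}

\begin{proof}
By \eqref{Eq_Energy},
\begin{equation}\label{Eq_EnergyLimit}
  \|\nabla_{a_i}\hat\Psi_i\|^2+\frac{\|\rd a_i\|^2+\|\mu(\Psi_i)\|^2}{\|\Psi_i\|^2}
  =m^2-\int_M\ip{\sR\hat\Psi_i}{\hat\Psi_i}+o(1).
\end{equation}
The sections $v_i:=[\hat\Psi_i]$ satisfy $|\nabla v_i|\leq|\nabla_{a_i}\hat\Psi_i|$. Hence a subsequence converges weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere to a section $\fI$ with $\|\fI\|=1$. Since $\|\mu(\hat\Psi_i)\|\lesssim\|\Psi_i\|^{-1}$, this section takes values in $\fM$.

By \eqref{Eq_FueterProjection}, $\fF_{B_i}v_i-m_i\pi_{v_i}v_i$ tends to zero in $L^2$. The expression $\fF v$ is linear in $\nabla v$, with coefficients which are bounded and depend continuously on $v\neq0$. We can thus pass to the weak limit on $\{\fI\neq0\}$, which gives \eqref{Eq_Fueter} there. On $\{\fI=0\}$ both sides of \eqref{Eq_Fueter} vanish.

By \eqref{Eq_FueterEnergy} the right-hand side of \eqref{Eq_EnergyLimit} converges to $\|\nabla\fI\|^2$. The remaining assertions now follow from the weak lower semicontinuity of $\|\nabla v_i\|$.
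\end{proof}

\begin{cor}\label{Cor_Coercive}
The set $\sW$ is closed. For every compact $K\subset\sP\setminus\sW$ there are $c,R_0>0$ such that
\[
  \|\nabla\sL_p(a,\Psi)\|\geq c\|\Psi\|\quad\text{whenever }p\in K\text{ and }\|\Psi\|\geq R_0.
\]
\end{cor}

\begin{proof}
The estimate follows from Proposition~\ref{Prop_Convergence} by contradiction. If $p_i\in\sW$ converge, then the corresponding normalised eigensections are bounded in $W^{1,2}$ by \eqref{Eq_FueterEnergy}. As in the preceding proof, a subsequence converges to an eigensection.
\end{proof}

Given a path $p(t)$ in $\sP$, the downward gradient flow equation in a general gauge is the following equation for $(a,\Psi)$ and a function $\xi$:
\begin{equation}\label{Eq_Flow}
  \dot a-\rd\xi=*\rd a-\mu(\Psi)\quad\text{and}\quad
  \bigl(\del_t+i\xi+\slD_{p(t)}+i\gamma(a)\bigr)\Psi=0.
\end{equation}
Its solutions satisfy
\begin{equation}\label{Eq_FlowEnergy}
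  \frac{\rd}{\rd t}\sL_{p(t)}(a,\Psi)=-\|\nabla\sL_{p(t)}\|^2+\frac12\int_M\ip{(\del_t\slD_{p(t)})\Psi}{\Psi}.
\end{equation}

\begin{prop}\label{Prop_Linfty}
Let $(a,\xi,\Psi)$ solve \eqref{Eq_Flow} on $[-1,1]\times M$, with $p(t)$ in a fixed compact set. Then
\[
  \|\Psi(0)\|_{L^\infty(M)}\lesssim\|\Psi\|_{L^2([-1,1]\times M)}.
\]
The constant does not depend on $\dot p$.
\end{prop}

\begin{proof}
Fix a connection $B_0$ and set $D:=\slD_{B_0}+i\gamma(a)$. Let $\nabla$ be the connection on $[-1,1]\times M$ defined by $B_0$ and $a+\xi\,\rd t$. We have $(\nabla_t+D)\Psi=q\Psi$ for a bounded endomorphism $q$. Applying $-\nabla_t+D$ and using \eqref{Eq_Weitzenbock} and \eqref{Eq_Flow} gives
\[
  \nabla^*\nabla\Psi+i\gamma(\mu(\Psi))\Psi+\sR\Psi=(-\nabla_t+D)(q\Psi).
\]
Pair this with $\zeta\Psi$ for a compactly supported $\zeta\geq0$, and integrate by parts on both sides. The moment map contributes $2\zeta|\mu(\Psi)|^2\geq0$. After absorbing the term $\zeta|\Psi||\nabla\Psi|$ we obtain
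\[
  \int\ip{\rd\zeta}{\rd|\Psi|^2}\lesssim\int(\zeta+|\rd\zeta|)|\Psi|^2.
\]
The assertion follows by Moser iteration.
\end{proof}

\section{The spectrum has bounded gaps}

To deal with $b_1(M)>0$ we close up \eqref{Eq_Flow} by charge conjugation. The resulting equation is of the type introduced by Nakamura \cite{Nak}.

\begin{proof}[Proof of Theorem~\ref{Thm_A}]
Trivialise $E$. The quaternionic structure of $\slS$ and complex conjugation on $E$ define an anti-linear isometry $\tau_0$ of $W$ which commutes with $\gamma$. Let $u$ be a gauge transformation of degree $\pm1$, with the sign to be chosen below. Set $\tau:=u\tau_0$ and $B':=u\cdot\bar B$. Then
\[
  \mu(\tau\Psi)=-\mu(\Psi)\quad\text{and}\quad\sL_{(B',m)}(-a,\tau\Psi)=\sL_{(B,m)}(a,\Psi),
\]
and $\fF_B$ and $\fF_{B'}$ have the same eigenvalues. Fix $\kappa>\|\gamma(B'-B)\|_{L^\infty}$ and suppose that $[m,m+\kappa]$ contains none of them. We derive a contradiction in two steps.

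Set $p_0:=(B,m)$ and $p_1:=(B',m+\kappa)$, so that $p_0<p_1$. Choose a smooth function $\beta\colon[0,1]\to[0,1]$ which equals $0$ near $0$, equals $1$ near $1$, and has $\beta'>0$ wherever $0<\beta<1$. For $T\gg1$ define
\[
  p(t):=\begin{cases}
    p_0+\beta(t)(p_1-p_0)&\text{for }0\leq t\leq1,\\
    \bigl(B',\,m+\kappa-\kappa\beta(\tfrac{t-1}{T})\bigr)&\text{for }1\leq t\leq T+1.
  \end{cases}
\]
Extend $p$ to $\R$ by $\slD_{p(t+T+1)}=\tau\slD_{p(t)}\tau^{-1}$. We consider solutions of \eqref{Eq_Flow} satisfying
\begin{equation}\label{Eq_Periodic}
  \dot\xi=\rd^*a\quad\text{and}\quad(a,\xi,\Psi)(t+T+1)=(-a,-\xi,\tau\Psi)(t).
\end{equation}
These are sections of real vector bundles over $S^1\times M$.

\setcounter{step}{0}
\begin{step}
For a suitable sign of $\deg u$, there are solutions with $\|\Psi\|_{W^{3,2}}$ arbitrarily large.
\end{step}

The equations for $(a,\xi)$ have the form $(\del_t+S)(a,\xi)=(-\mu(\Psi),0)$, where $S(a,\xi)=(-{*\rd a}-\rd\xi,-\rd^*a)$ is elliptic and self-adjoint. On anti-periodic sections $\del_t$ has non-zero imaginary eigenvalues, so $\del_t+S$ is invertible. Thus $(a,\xi)$ is a quadratic function of $\Psi$.

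The remaining equation is $P\Psi+K(\Psi)=0$, with $P:=\del_t+\slD_{p(t)}\colon W^{3,2}\to W^{2,2}$. The map $K$ is odd. It is also compact, because it is continuous and bounded on bounded sets as a map into $W^{3,2}$. By homotopy invariance, the index of $P$ can be computed with $B$ the product connection. It is then twice the complex spectral flow from $\slD_B$ to $\slD_{u\cdot B}$, that is, $\pm2\deg u$ \cite{APS}. Choose $u$ so that the index is positive. By the Borsuk--Ulam theorem, an odd compact perturbation of a Fredholm operator of positive index has a zero on every sphere about the origin.

\begin{step}
If $T\gg1$, then $\|\Psi\|_{W^{3,2}}$ is bounded on the set of solutions.
\end{step}

The function $\sL_{p(t)}(a,\Psi)$ is periodic. By \eqref{Eq_FlowEnergy},
\[
  \int_0^{T+1}\Bigl(\|\nabla\sL_{p(t)}\|^2-\frac12\int_M\ip{(\del_t\slD_{p(t)})\Psi}{\Psi}\Bigr)\rd t=0.
\]
We claim that the integrand is at least $c\|\Psi(t)\|^2-C$, for some $c,C>0$.

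On $[0,1]$ both of its terms are non-negative, since $p_0<p_1$. Where $\beta$ is close to $0$ or $1$, the path lies outside $\sW$ and Corollary~\ref{Cor_Coercive} applies. On the rest of $[0,1]$, $\beta'$ is bounded away from zero and the second term suffices. On $[1,T+1]$ the path lies in a compact subset of $\sP\setminus\sW$ which is independent of $T$, and $|\del_t\slD_{p(t)}|\lesssim1/T$. The claim follows for $T\gg1$.

Hence $\Psi$ is bounded in $L^2(S^1\times M)$, and in $L^\infty$ by Proposition~\ref{Prop_Linfty}. Elliptic estimates for \eqref{Eq_Flow} and \eqref{Eq_Periodic} now bound all derivatives. This contradicts Step~1.
\end{proof}

\section{A frequency function}

In this section $B$ is fixed and $m$ ranges over a compact interval.

\subsection{Almost monotonicity}

Let $\Phi$ be either the spinor of a solution of \eqref{Eq_SW}, with $\nabla=\nabla_a$, or a Fueter eigensection, in which case $\mu(\Phi)=0$. Following Taubes and \cite[Section 4]{HW}, for $x\in M$ set
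\[
  H(r):=\int_{B_r(x)}|\nabla\Phi|^2+2|\mu(\Phi)|^2,\qquad
  h(r):=\int_{\del B_r(x)}|\Phi|^2,\qquad\scN:=\frac{rH}{h}.
\]
We check that the mass does not destroy the monotonicity of $\scN$.

\begin{prop}\label{Prop_Frequency}
We have $\int_{B_r(x)}|\Phi|^2\lesssim rh(r)$. Almost everywhere on $\{h>0\}$,
\[
  (\log h)'=\frac{2+2\scN}{r}+O(r)\quad\text{and}\quad\scN'\geq-cr(1+\scN).
\]
\end{prop}

\begin{proof}
By \eqref{Eq_Weitzenbock} or \eqref{Eq_FueterLaplace} respectively,
\[
  \tfrac12\Delta|\Phi|^2+|\nabla\Phi|^2+2|\mu(\Phi)|^2=O(|\Phi|^2).
\]
The first assertion follows from the mean value inequality. With $K:=\int_{\del B_r}\ip{\nabla_r\Phi}{\Phi}$ we also obtain
\[
  K=H+O(rh)\quad\text{and}\quad h'=2h/r+2K+O(rh).
\]
This gives the formula for $(\log h)'$, as well as
\begin{equation}\label{Eq_NPrime}
  \scN'=\frac rh\Bigl(H'-\frac Hr-\frac{2HK}{h}\Bigr)+O(r\scN).
\end{equation}
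We may assume that the bracket is negative. Then $H'\lesssim(1+\scN)^2h/r^2$.

Let $(e_1,e_2,\del_r)$ be an oriented orthonormal frame. The equation for $\Phi$ is equivalent to
\[
  \mathcal D\Phi:=\gamma_2\nabla_1\Phi-\gamma_1\nabla_2\Phi=\nabla_r\Phi+m\gamma_r\Phi.
\]
We have $|\mathcal D\Phi|^2=|\nabla_1\Phi|^2+|\nabla_2\Phi|^2+2\ip{\gamma_r\nabla_1\Phi}{\nabla_2\Phi}$. Since $\nabla_j\del_r=e_j/r+O(r)$, the $1$--form $\theta:=\ip{\gamma_r\Phi}{\nabla\Phi}$ on $\del B_r$ satisfies
\begin{multline*}
  \rd\theta(e_1,e_2)=2\ip{\gamma_r\nabla_1\Phi}{\nabla_2\Phi}+\frac1r\ip{\Phi}{\mathcal D\Phi}-2\mu(\Phi)(\del_r)^2\\
  +O\bigl(|\Phi|^2+r|\Phi||\nabla\Phi|\bigr).
\end{multline*}
The integral of $\rd\theta$ vanishes. For eigensections this holds for almost every $r$, by Proposition~\ref{Prop_Stokes}. By the bound on $H'$, the error term integrates to $O((1+\scN)h)$. Therefore
\[
  H'\geq\frac Kr+\int_{\del B_r}\Bigl(2|\nabla_r\Phi|^2+2m\ip{\nabla_r\Phi}{\gamma_r\Phi}\Bigr)-c(1+\scN)h.
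\]
Write $\nabla_r\Phi=(K/h)\Phi+\Xi$. Because $\ip{\Phi}{\gamma_r\Phi}=0$, the integral equals
\[
  \frac{2K^2}{h}+\int_{\del B_r}\bigl(2|\Xi|^2+2m\ip{\Xi}{\gamma_r\Phi}\bigr)\geq\frac{2K^2}{h}-\frac{m^2}{2}h.
\]
Since $K=H+O(rh)$, the bracket in \eqref{Eq_NPrime} is at least $-c(1+\scN)h$.
\end{proof}

\begin{cor}\label{Cor_NowhereDense}
The zero set $Z$ of a Fueter eigensection is nowhere-dense.
\end{cor}

\begin{proof}
Otherwise, since $M$ is connected and $Z\neq M$, there are $x\in M$ and $0<s<r_0$ such that $h=0$ on $(0,s]$ and $h>0$ on $(s,r_0]$. By Proposition~\ref{Prop_Frequency}, $\scN$ is bounded on $(s,r_0]$, and hence so is $\log h$. This contradicts $h(s)=0$.
\end{proof}

\subsection{Large solutions are real}

Now let $n=2$, so that $W=V\otimes\bC$. For $\Psi=\phi+i\psi$ with $\phi,\psi\in V$ we have $\mu(\Psi)(e_j)=\ip{\gamma_j\phi}{\psi}$. The complex bilinear extension of the inner product of $V$ satisfies
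\begin{equation}\label{Eq_Quadric}
  |\Psi\cdot\Psi|^2=|\Psi|^4-4|\mu(\Psi)|^2.
\end{equation}
The next proposition describes the moduli space near a nowhere-vanishing eigenspinor. It is related to the deformation theory in \cite{DW20}, but has a direct proof.

\begin{prop}\label{Prop_Real}
Let $n=2$ and $b_1(M)=0$. Let $J$ be a compact interval which contains no eigenvalue of a singular eigensection of $\fF_B$. If $m\in J$, and $(a,\Psi)$ solves \eqref{Eq_SW} with $\rd^*a=0$ and $\|\Psi\|$ sufficiently large, then the following hold:
\begin{enumerate}
\item $a=0$ and $\Psi=e^{i\vartheta}\phi$, where $\vartheta$ is constant and $\phi\in\Gamma(V)$ satisfies $\slD_B\phi=m\phi$.
\item The kernel of the Hessian of $\sL_{(B,m)}$ on $\ker\rd^*\oplus\Gamma(W)$ at $(0,\phi)$ is $\ker(\slD_B-m)|_V\oplus\R i\phi$.
\end{enumerate}
\end{prop}

\begin{proof}
The proof has four steps.

\setcounter{step}{0}
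\begin{step}
As $\|\Psi\|\to\infty$, we have $1+|\nabla_a\Psi|+|\mu(\Psi)|=o(|\Psi|^2)$ uniformly on $M$.
\end{step}

Consider solutions with $\|\Psi_i\|\to\infty$, and arbitrary points $x_i$. The limit $\fI$ from Proposition~\ref{Prop_Convergence} vanishes nowhere by hypothesis, so it is smooth. For fixed $r$, Propositions~\ref{Prop_Convergence} and~\ref{Prop_Frequency} show that the functions based at $x_i$ satisfy
\[
  h_i(r)\to\infty\quad\text{and}\quad\limsup\scN_i(r)\leq C_\fI r^2.
\]
Choose $r_i\to0$ with $h_i(r_i)=1$. By almost monotonicity, $\scN_i(r_i)\to0$.

Rescale $B_{r_i}(x_i)$ to unit size and multiply $\Psi_i$ by $r_i$. The result solves \eqref{Eq_SW} with mass $r_im_i$, and with metric and connection converging to the flat ones. It satisfies
\[
  \int_{\del B_1}|\Psi_i|^2=1\quad\text{and}\quad\int_{B_1}|\nabla_{a_i}\Psi_i|^2+2|\rd a_i|^2\to0.
\]
In Coulomb gauge on $B_1$, $a_i\to0$ in $W^{1,2}$. Along a subsequence $\Psi_i$ then converges in $W^{1,2}$ to a non-zero constant in $\mu^{-1}(0)$. By elliptic estimates the convergence is $C^1$ on $B_{1/2}$. Scaling back proves the assertion at $x_i$.

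\begin{step}
There is an $\epsilon>0$ with the following property. Let $\phi$ be a nowhere-vanishing section of $V$, defined up to sign, with $\omega:=1+|\nabla\phi|/|\phi|\leq\epsilon|\phi|$. If $b,\eta\in\Omega^1(M)$ satisfy
\begin{equation}\label{Eq_Imaginary}
  (\slD_B-m)(\gamma(\eta)\phi)+\gamma(b)\phi=0\quad\text{and}\quad *\rd b=|\phi|^2\eta,
\end{equation}
then $b=\eta=0$.
\end{step}

We have $\slD_B(\gamma(\eta)\phi)=\gamma(*\rd\eta)\phi+(\rd^*\eta)\phi+O(|\eta||\nabla\phi|)$. The component of the first equation orthogonal to $\phi$ thus gives $*\rd\eta=-b+O(\omega|\eta|)$. Hence
\[
  \int_M|\phi|^2|\eta|^2=\int_M\ip{b}{*\rd\eta}
  \leq-\frac12\int_M|b|^2+c\epsilon^2\int_M|\phi|^2|\eta|^2.
\]
For small $\epsilon$ this forces $b=\eta=0$.

\begin{step}
We prove the first assertion.
\end{step}

By Step~1 and \eqref{Eq_Quadric}, $\Psi\cdot\Psi$ vanishes nowhere. Locally there is a gauge transformation, unique up to sign, which makes $\Psi\cdot\Psi$ positive. It transforms $a$ into a globally defined $1$--form $b$. It transforms $\Psi$ into $\phi+i\psi$ with $\psi\perp\phi$ and $|\psi|<|\phi|$. Thus $\psi=\gamma(\eta)\phi$ for a globally defined $1$--form $\eta$.

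The imaginary part of the Dirac equation and the curvature equation are precisely \eqref{Eq_Imaginary}. In this gauge $\operatorname{Im}(\Psi\cdot\nabla_b\Psi)=(\Psi\cdot\Psi)\,b$, so
\[
  |\nabla\phi|\leq|\nabla_b\Psi|+|b||\Psi|\lesssim|\nabla_b\Psi|.
\]
By Step~1, $\omega=o(|\phi|)$, and Step~2 gives $b=\eta=0$. It follows that $\rd a=0$, hence $a=0$, and the local gauge transformations are constant.

\begin{step}
We prove the second assertion.
\end{step}

An element $(\alpha,\phi'+i\psi)$ of the kernel satisfies
\[
  (\slD_B-m)\phi'=0\quad\text{and}\quad(\slD_B-m)\psi+\gamma(\alpha)\phi=0,
\]
and $*\rd\alpha$ is the coclosed part of $\ip{\gamma(\cdot)\phi}{\psi}$. The latter form is already coclosed, because its divergence is
\[
  \ip{\slD_B\phi}{\psi}-\ip{\phi}{\slD_B\psi}=\ip{\phi}{\gamma(\alpha)\phi}=0.
\]
Write $\psi=f\phi+\gamma(\eta)\phi$. Then $b:=\alpha+\rd f$ and $\eta$ solve \eqref{Eq_Imaginary}, so both vanish. Since $\rd^*\alpha=0$, we conclude that $\alpha=0$ and that $f$ is constant.
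\end{proof}

\section{A non-linear spectral flow}\label{Sec_Flow}

From now on $b_1(M)=0$. Set $\sV:=\ker\rd^*\oplus\Gamma(W)$, and denote its $W^{s,2}$--completion by $\sV^s$. The group $G$ is either $\Uone$, acting by scalar multiplication on $\Psi$, or, if $n=2$, the group $\Otwo$ generated by $\Uone$ and $\tau(a,\Psi):=(-a,\bar\Psi)$. Accordingly,
\[
  \mathsf R:=H_G^*(\mathrm{pt})=\Z_2[U]\quad\text{or}\quad\mathsf R=\Z_2[w,U].
\]
Here $U$ is the Euler class of $\bC$, of degree two, and $w$ is the first Stiefel--Whitney class.

\subsection{The Conley index}

On $\sV$ we consider \eqref{Eq_Flow} with $\xi$ determined by $\rd^*(\mu(\Psi)-\rd\xi)=0$ and $\int_M\xi=0$. We allow the parameter to depend on $\Psi$ in the following way. Given $p<p'$, set
\[
  \rho(\Psi):=\frac12\int_M\ip{(\slD_p-\slD_{p'})\Psi}{\Psi}.
\]
This is comparable to $\|\Psi\|^2$, and $\sL_{p'}=\sL_p-\rho$. If $g$ is a smooth function with $0\leq g'\leq1$, then the gradient of $\sL_p-g(\rho)$ is that of $\sL$ at the parameter $p+g'(\rho)(p'-p)$. By the \emph{flow of} $\sL_p-g(\rho)$ we mean \eqref{Eq_Flow} with this parameter. The functional decreases along its flow at a rate equal to the squared norm of its gradient.

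Fix a reference connection $B_0$ and set $\ell:=(-{*\rd})\oplus\slD_{B_0}$. All these flows are $G$--equivariant and have the form
\[
  \dot x+\ell x+c(x)=0,
\]
with $c\colon\sV^2\to\sV^2$ Lipschitz on bounded sets. A \emph{trajectory} is a bounded solution $\R\to\sV^2$. By Duhamel's formula, a bounded solution of $\dot x+\ell x=y$ on $\R$ satisfies
\begin{equation}\label{Eq_Duhamel}
  \sup_t\|x\|_{W^{s+7/8,2}}\lesssim\sup_t\|y\|_{W^{s,2}}+\sup_t\|\pi_{\ker\ell}\,x\|.
\end{equation}
Hence trajectories are smooth and precompact, and their limit sets consist of critical points.

\begin{prop}\label{Prop_Bounded}
If $p\notin\sW$, then the trajectories of $\sL_p$ lie in a bounded subset of $\sV^2$. The same holds for $\sL_p-g(\rho)$, provided $p'\notin\sW$ and $g'=1$ on some half-line $[R,\infty)$. The bounds are uniform in compact families of such data with $R$ fixed.
\end{prop}

\begin{proof}
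Denote the functional by $\sL$. By Corollary~\ref{Cor_Coercive}, there is an $R_0$ such that $\|\nabla\sL\|\geq c\|\Psi\|$ whenever $\|\Psi\|\geq R_0$. Together with \eqref{Eq_Energy} this shows that the critical values lie in a bounded interval, say of length $C$. Wherever $\|\Psi\|\geq R_0$,
\begin{equation}\label{Eq_NormGrowth}
  \Bigl|\frac{\rd}{\rd t}\|\Psi\|^2\Bigr|\leq2\|\Psi\|\|\nabla\sL\|\leq-\frac2c\,\frac{\rd\sL}{\rd t}.
\end{equation}
Thus $\|\Psi\|^2\leq R_0^2+2C/c$ along every trajectory. Proposition~\ref{Prop_Linfty} then bounds $\Psi$ in $L^\infty$.

Now apply \eqref{Eq_Duhamel} alternately to $a$ and to $\Psi$. The first round bounds both in $W^{7/8,2}$. Since $L^\infty\cap W^{7/8,2}$ is an algebra, the second round bounds them in $W^{7/4,2}$. This is again an algebra, and a third round gives the assertion.
\end{proof}

We use the equivariant Conley index \cite{Con,Flo} and Manolescu's method of finite-dimensional approximation \cite{Man03}. Let $\sV_\Lambda$ be the sum of the eigenspaces of $\ell$ with eigenvalues in $[-\Lambda,\Lambda]$, and consider on it the flow $\dot x+\ell x+\pi_\Lambda c(x)=0$. By \eqref{Eq_Duhamel} and the Arzel\`a--Ascoli theorem, trajectories of these flows which are uniformly bounded in $\sV^2$ subconverge in $C^0_{\mathrm{loc}}(\R,\sV^2)$ to a trajectory as $\Lambda\to\infty$. This has the following standard consequences, proved as in \cite{Man03}.
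\begin{itemize}
\item Suppose that $N\subset\sV^2$ is closed, bounded and $G$--invariant, and that all trajectories in $N$ stay away from its boundary. Then $N\cap\sV_\Lambda$ is an isolating neighbourhood for $\Lambda\gg1$, uniformly in compact families. Two such sets containing the same trajectories isolate the same invariant set for $\Lambda\gg1$.
\item The resulting Conley index is invariant under continuation. Increasing $\Lambda$ suspends it by the additional negative eigenspaces of $\ell$.
\end{itemize}

For $p\notin\sW$ let $X(p)$ be the Conley index obtained from a large ball in $\sV^2$. On $\sV^{\Uone}=\ker\rd^*$ the flow is linear and hyperbolic. Therefore $X(p)^{\Uone}$ is a representation sphere, whose dimension we denote by $d^-$. Restriction and the Thom isomorphism give an $\mathsf R$--linear map
\[
  \mathrm{res}\colon\tilde H_G^{*+d^-}(X(p))\to\tilde H_G^{*+d^-}(X(p)^{\Uone})=\mathsf R.
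\]

\begin{definition}
Let $N_\Lambda$ be the complex dimension of the negative spectral subspace of $\slD_{B_0}$ in $\sV_\Lambda$. Set
\[
  I(p):=U^{-N_\Lambda}\im(\mathrm{res})\subset\mathsf R[U^{-1}].
\]
\end{definition}

This is a variant of the ideal-valued index of \cite{FH} and of the invariants in \cite{Fro,Man16}. It is independent of $\Lambda\gg1$ and locally constant in $p$. It contains a power of $U$, because $\Psi$ is a nowhere-vanishing equivariant map from $\sV_\Lambda\setminus\sV^{\Uone}$ to a sum of copies of $\bC$, so that $U$ acts nilpotently on $H_G^*(X(p),X(p)^{\Uone})$.

\begin{prop}\label{Prop_Gauge}
With a suitable sign convention for the degree, $I(u\cdot p)=U^{\deg u}I(p)$.
\end{prop}

\begin{proof}
The gauge transformation $u$ commutes with $G$. It identifies the construction for $(p,B_0)$ with the one for $(u\cdot p,u\cdot B_0)$. Move the reference connection from $u\cdot B_0$ back to $B_0$ along a segment. Subdivide the segment so that, on each piece, there is a large $\Lambda$ for which $\pm\Lambda$ is never an eigenvalue. On such a piece the spaces $\sV_\Lambda$ form a vector bundle, and continuation identifies the Conley indices. Only $N_\Lambda$ changes, and it changes by the spectral flow. The total spectral flow is $\pm\deg u$ \cite{APS}.
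\end{proof}

\subsection{Monotonicity}

The following construction is modelled on the Hamiltonians used in symplectic homology \cite{Vit}. Fix a smooth function $f$ with $f=0$ on $(-\infty,1]$, $f''>0$ on $(1,2)$ and $f'=1$ on $[2,\infty)$. For $p<p'$ and $R\gg1$ set
\[
  \sL^R:=\sL_p-Rf(\rho/R).
\]
We call a critical point of $\sL^R$ \emph{outer} if $\rho>R$.

\begin{prop}\label{Prop_Triangle}
Let $p<p'$ both lie outside $\sW$, and let $R\gg1$. Then the outer critical points and the trajectories between them form an isolated invariant set. For $\Lambda\gg1$ its Conley index $Y$ fits into an exact sequence
\[
  \cdots\to\tilde H_G^*(X(p'))\to\tilde H_G^*(X(p))\xrightarrow{\ \delta\ }\tilde H_G^{*+1}(Y)\to\cdots,
\]
in which the first map commutes with $\mathrm{res}$. In particular, $I(p')\subset I(p)$.
\end{prop}

\begin{proof}
Proposition~\ref{Prop_Bounded} applies uniformly to the linear homotopy from $\sL^R$ to $\sL_{p'}$. Hence the set of all trajectories of $\sL^R$ has Conley index $X(p')$.

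The critical points with $\rho\leq R$ are those of $\sL_p$, and their values are bounded independently of $R$. An outer critical point solves \eqref{Eq_SW} for the parameter $p+f'(t)(p'-p)$, where $t:=\rho/R$. Since $p,p'\notin\sW$, Corollary~\ref{Cor_Coercive} shows that $t<2$ and $f'(t)\geq\sigma$, with $\sigma>0$ independent of $R\gg1$. The critical value is
\[
  R\bigl(tf'(t)-f(t)\bigr)-\frac12\int_Ma\wedge\rd a.
\]
Here $tf'(t)-f(t)=\int_1^tsf''(s)\,\rd s\geq\sigma$. By Proposition~\ref{Prop_Convergence}, $|\int_Ma\wedge\rd a|\lesssim\|\rd a\|^2=o(R)$. Therefore the level $\sigma R/2$ separates the outer critical points from the others.

A trajectory below this level loses an amount of action which is bounded independently of $R$. By \eqref{Eq_NormGrowth} it never reaches $\rho=R$. Such trajectories are therefore exactly the trajectories of $\sL_p$.

By the compactness of approximate trajectories, for $\Lambda\gg1$ the trajectories in a fixed large ball of $\sV_\Lambda$ cross the level $\sigma R/2$ transversely and downwards. We obtain an attractor--repeller pair, and hence a cofibre sequence
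\[
  X(p)\to X(p')\to Y.
\]
The repeller contains no fixed points of $\Uone$, so the first map is an equivalence on $\Uone$--fixed sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_C}]
Take $G=\Uone$ and define $\fh(p)$ by $I(p)=U^{\fh(p)}\Z_2[U]$. The assertions follow from Propositions~\ref{Prop_Gauge} and~\ref{Prop_Triangle}.
\end{proof}

\begin{remark}\label{Rmk_Reverse}
Reversing time does not change the set of trajectories. Thus everything in this section also applies to the reversed flow, which decreases $-\sL$. In Proposition~\ref{Prop_Triangle} the roles of $p$ and $p'$ are then exchanged, and $\sL^R$ is replaced by $-\sL_{p'}-Rf(\rho/R)$. The resulting ideals satisfy $I^\vee(p)\subset I^\vee(p')$ for $p<p'$, and $I^\vee(u\cdot p)=U^{-\deg u}I^\vee(p)$.
\end{remark}

\section{Multiple eigenvalues force singular eigenspinors}

In this section $n=2$, $G=\Otwo$ and $B_0=B$. Fix a gauge transformation $u$ of degree one and a number
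\[
  \kappa>\|\gamma(u\cdot B-B)\|_{L^\infty}.
\]
Theorem~\ref{Thm_B} is a consequence of the following.

\begin{prop}\label{Prop_Simple}
Let $\lambda$ be an eigenvalue of $\slD_B$ on $V$, of real multiplicity $r$. If $J:=[\lambda-\kappa,\lambda+\kappa]$ contains no eigenvalue of a singular eigensection of $\fF_B$, then $r=1$.
\end{prop}

\begin{proof}
Every eigensection with eigenvalue in $J$ is an eigenspinor of $\slD_B$ on $V\otimes\fl$, for one of the finitely many Euclidean line bundles $\fl$ over $M$. Hence $J$ contains only finitely many eigenvalues of $\fF_B$. We call the other points of $J$ \emph{regular}.

Only finitely many flows occur below, so we can fix first $R\gg1$ and then $\Lambda\gg1$. For regular $m$ write
\[
  X_m:=X(B,m)\quad\text{and}\quad I_m:=U^{N_\Lambda}I(B,m)\subset\mathsf R.
\]
Let $k(m)$ be the number of eigenvalues of $\slD_B$ on $V$ in $[-\Lambda,m)$, counted with multiplicity. We proceed in four steps.

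\setcounter{step}{0}
\begin{step}
After inverting $w$, the map $\mathrm{res}$ for $X_m$ is injective and has image $U^{k(m)}\mathsf R[w^{-1}]$. In particular, $I_m\subset U^{k(m)}\mathsf R$.
\end{step}

The group $G$ acts freely outside the closed invariant subset
\[
  \sV':=\sV_\Lambda^{\Uone}\cup G\cdot\sV_\Lambda^{\tau}.
\]
Thus, after inverting $w$, the equivariant cohomology of a Conley index agrees with that of the index of the flow restricted to $\sV'$. On $\sV_\Lambda^\tau$ we have $a=0$ and $\Psi$ is real, so $\mu(\Psi)=0$. On $\sV'$ the flow therefore coincides with the linear flow of $(-{*\rd})\oplus(\slD_B-m)$. The index of this linear flow is the suspension of $X_m^{\Uone}$ by $\bC^{k(m)}$, and for it $\mathrm{res}$ is multiplication by $U^{k(m)}$.

\begin{step}
If $m<m'$ are regular, then $I_{m'}=I_m\cap U^{k(m')}\mathsf R$.
\end{step}

It suffices to treat the case in which the midpoint $\lambda'$ of $[m,m']$ is the only eigenvalue of $\fF_B$ in that interval. Let $r'\geq0$ be the multiplicity of $\lambda'$ for $\slD_B$ on $V$, and apply Proposition~\ref{Prop_Triangle}. By Proposition~\ref{Prop_Real}, the outer critical points are the pairs $(0,e^{i\vartheta}\phi)$ with $\slD_B\phi=\lambda'\phi$ and $f'(\rho/R)=\frac12$. If $r'=0$ there are none, and $Y$ is trivial. Otherwise they form a connected manifold
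\[
  \sO=G\times_{\langle-1,\tau\rangle}S^{r'-1}\subset\sV_\Lambda
\]
of dimension $r'$, on which $\sL^R$ is constant. Hence $Y$ is the Conley index of $\sO$.

Near $\sO$, replace the term $i\xi\Psi$ in the flow by $is\xi\Psi$ with $s\in[0,1]$. The derivative of $\sL^R$ along this flow is affine in $s$, and for $s=0,1$ it is negative away from critical points. So $\sO$ remains isolated, and $Y$ can be computed from the gradient flow of $\sL^R|_{\sV_\Lambda}$.

By Proposition~\ref{Prop_Real}, the kernel of the Hessian of $\sL_{(B,\lambda')}$ along $\sO$ is the sum of $T\sO$ and the radial line. The same is true on $\sV_\Lambda$ for $\Lambda\gg1$. Indeed, the Hessian is a bounded perturbation of $\ell$, so unit vectors in any additional kernel would subconverge as $\Lambda\to\infty$. The term $-Rf(\rho/R)$ makes the radial direction negative. Therefore $\sO$ is a Morse--Bott critical manifold, and $Y$ is the Thom space of a $G$--vector bundle over $\sO$. Up to a shift in degree,
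\[
  \tilde H_G^*(Y)=H_G^*(\sO)=H^*(\R P^{r'-1})\otimes\Z_2[w].
\]
This module has no $w$--torsion.

Now let $\alpha\in\tilde H_G^*(X_m)$ satisfy $\mathrm{res}\,\alpha\in U^{k(m')}\mathsf R$. By Step~1, $w^j\alpha$ comes from $X_{m'}$ for some $j$. Thus $w^j\delta\alpha=0$, hence $\delta\alpha=0$, and $\alpha$ itself comes from $X_{m'}$. This proves one inclusion. The other follows from Proposition~\ref{Prop_Triangle} and Step~1.

\begin{step}
For sufficiently small $\epsilon>0$ we have $U^k\in I_{\lambda-\epsilon}$, where $k:=k(\lambda-\epsilon)$.
\end{step}

By the choice of $\kappa$, there is a regular $m\in J$ with $u\cdot(B,m)<(B,\lambda-\epsilon)$. Step~2 and Propositions~\ref{Prop_Gauge} and~\ref{Prop_Triangle} give
\[
  I_m\cap U^k\mathsf R=I_{\lambda-\epsilon}\subset UI_m.
\]
Recall that $I_m$ contains a power of $U$. Let $j\geq k$ be minimal with $U^j\in I_m$. The displayed inclusion shows that $U^{j-1}\in I_m$. Hence $j=k$.

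\begin{step}
We prove that $r=1$.
\end{step}

Consider the manifold $\sO$ of Step~2 for $m=\lambda-\epsilon$ and $m'=\lambda+\epsilon$. Let $\nu^-$ and $\nu^+$ be the numbers of negative and positive eigenvalues of the Hessian of $\sL_{(B,\lambda)}|_{\sV_\Lambda}$ along $\sO$. Its kernel has dimension $r+1$, so
\begin{equation}\label{Eq_Count}
  \nu^-+\nu^+=\dim\sV_\Lambda-r-1.
\end{equation}

By Step~3 there is a class $\alpha\in\tilde H_G^{d^-+2k}(X_{\lambda-\epsilon})$ with $\mathrm{res}\,\alpha=U^k$. It does not come from $X_{\lambda+\epsilon}$, because $I_{\lambda+\epsilon}\subset U^{k+r}\mathsf R$. Thus $\delta\alpha\neq0$. Since $Y$ is the Thom space of a bundle of rank $\nu^-+1$, it has no cohomology below that degree. Consequently
\[
  \nu^-\leq d^-+2k.
\]

Now repeat the entire argument for the reversed flow, as in Remark~\ref{Rmk_Reverse}, using $[\lambda,\lambda+\kappa]$ in place of $[\lambda-\kappa,\lambda]$. The critical manifold is the same $\sO$, and the rank of its unstable bundle is $\nu^++1$. We obtain
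\[
  \nu^+\leq d^++2k^+,
\]
where $d^+:=\dim\sV_\Lambda^{\Uone}-d^-$ and $k^+$ is the number of eigenvalues of $\slD_B$ on $V$ in $(\lambda,\Lambda]$.

Since $\dim\sV_\Lambda=d^-+d^++2(k+r+k^+)$, the two inequalities add up to
\[
  \nu^-+\nu^+\leq\dim\sV_\Lambda-2r.
\]
Comparison with \eqref{Eq_Count} gives $r\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_B}]
Let $B$ be the product connection, so that $V=\slS$. The gauge transformation $u$ can be chosen to be the identity outside a given ball of radius $r$ as in the statement, with $|\rd u|$ at most an absolute constant times $1/r$. This gives the asserted value of $\kappa$.

Along the segment from $B$ to $u\cdot B$ each eigenvalue moves by less than $\kappa$, while the spectrum is shifted by one step. Hence consecutive eigenvalues of the Dirac operator differ by less than $\kappa$. The middle third of any closed interval of length $3\kappa$ therefore contains an eigenvalue $\lambda$. The Dirac operator is quaternion-linear, so the real multiplicity of $\lambda$ is at least four. Proposition~\ref{Prop_Simple} now proves the first assertion.

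Suppose that a singular $\Z_2$ eigenspinor $\phi$ is not branched, and extend $\fl$ to $M$. The sections $\max\{|\phi|-\epsilon,0\}\,\phi/|\phi|$ have compact support in $M\setminus Z$ and converge in $W^{1,2}$ as $\epsilon\to0$. Thus $\phi$, extended by zero, is a $W^{1,2}$ eigenspinor on $M$ for the spin structure twisted by $\fl$. It is therefore smooth, and it has a zero. Hermann \cite{Her} proved that, on a closed connected spin three--manifold with a generic metric, all eigenspinors with non-zero eigenvalue vanish nowhere. Applying this to the finitely many spin structures of $M$ proves the second assertion.
\end{proof}

\appendix
\section{Fueter sections of class $W^{1,2}$}\label{App}

The map $\Psi\mapsto2^{-1/2}(\Psi\Psi^*/|\Psi|,|\Psi|)$ embeds $W/\Uone$ into the Euclidean vector bundle $\End(W)\oplus\R$, isometrically on each fibre and compatibly with parallel transport. A section of $W/\Uone$ or of $\fM$ is \emph{of class $W^{1,2}$} if it is so as a section of this vector bundle.

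At $v=[\Psi]\neq0$ the vertical tangent space of $W/\Uone$ is $(i\Psi)^\perp$, and we identify $v$ with the radial vector $\Psi$. Let $\pi_v$ be the orthogonal projection onto the complement of the span of $i\Psi$ and the $i\gamma_j\Psi$. Define
\[
  \fF_Bv:=\pi_v\sum_j\gamma_j\nabla_jv
\]
where $v\neq0$, and $\fF_Bv:=0$ elsewhere. For every $1$--form $a$,
\begin{equation}\label{Eq_FueterProjection}
  \fF_B[\Psi]=\pi_{[\Psi]}(\slD_B+i\gamma(a))\Psi.
\end{equation}
If $\mu(\Psi)=0$, then $\im\pi_v$ is the vertical tangent space of $\fM$. It contains $v$ and is preserved by $\gamma$. Thus on sections of $\fM$ this is the Fueter operator of \cite[Appendix A]{HW}. A smooth nowhere-vanishing section $v$ of $\fM$ lifts to a pair $(A,\Psi)$ with $\nabla_A\Psi=\nabla v$, and hence with $\slD_{A\otimes B}\Psi=\fF_Bv$.

For $n=2$ the next two propositions are close to results of Li, Parise and Zhang \cite{LPZ}. The comparison argument for H\"older continuity follows Almgren, as presented in \cite{DLS}.

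\begin{prop}\label{Prop_Stokes}
Let $\Sigma\subset M$ be a closed oriented submanifold of dimension two or three. Let $\Theta$ be a form of degree $\dim\Sigma-1$ on $\fM|_\Sigma\setminus0$ which is a finite sum of terms $\beta\wedge\ip{\gamma(X)v}{\nabla v}$, with $\beta$ a smooth form on $\Sigma$ and $X$ a smooth section of $TM|_\Sigma$. Then $\int_{\{v\neq0\}}v^*\rd\Theta=0$ for every $W^{1,2}$ section $v$ of $\fM|_\Sigma$.

In particular, every $W^{1,2}$ section $v$ of $\fM$ satisfies
\begin{equation}\label{Eq_FueterEnergy}
  \int_M|\fF_Bv|^2=\int_M|\nabla v|^2+\ip{\sR v}{v}.
\end{equation}
\end{prop}

\begin{proof}
Let $\chi_\epsilon$ be a cut-off function which is supported in $[\epsilon,2/\epsilon]$, equals one on $[2\epsilon,1/\epsilon]$, and satisfies $|t\chi_\epsilon'(t)|\lesssim1$. The form $\chi_\epsilon(|v|)\Theta$ extends to the ambient vector bundle as a sum of terms $\beta\wedge\vartheta$, with $\vartheta$ a compactly supported smooth $1$--form. The pullback of its differential is at most quadratic in $\nabla v$. Its integral therefore vanishes, by approximation with smooth sections of the vector bundle. The term containing $\chi_\epsilon'$ is bounded by a multiple of $|\nabla v|^2$ and tends to zero pointwise. Dominated convergence proves the first assertion.

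Since $\mu=0$ on $\fM$, the curvature of $A$ drops out of \eqref{Eq_Weitzenbock} when it is paired with $\Psi$. This leaves the identity of $1$--jets
\[
  \bigl(|\fF_Bv|^2-|\nabla v|^2-\ip{\sR v}{v}\bigr)\mathrm{vol}=\pm\,v^*\rd\Theta,
  \qquad\Theta:=\sum_je^j\wedge\ip{\gamma_jv}{\nabla v},
\]
from which \eqref{Eq_FueterEnergy} follows.
\end{proof}

\begin{prop}\label{Prop_Regularity}
A Fueter eigensection $\fI$ is H\"older continuous, and it is smooth where it does not vanish. In the sense of distributions,
\begin{equation}\label{Eq_FueterLaplace}
  \tfrac12\Delta|\fI|^2+|\nabla\fI|^2=m^2|\fI|^2-\ip{\sR\fI}{\fI}.
\end{equation}
\end{prop}

\begin{proof}
Denote the fibre of $\fM$ by $C\subset\R^N$. It is a cone over a compact manifold.

\setcounter{step}{0}
\begin{step}
The identity \eqref{Eq_FueterLaplace} holds, and $\fI$ is bounded.
\end{step}

For $\zeta\in C^\infty(M)$ and small $t$, the section $v:=(1+t\zeta)\fI$ satisfies $\fF_Bv=mv+t\gamma(\rd\zeta)\fI$. Differentiating \eqref{Eq_FueterEnergy} at $t=0$ gives \eqref{Eq_FueterLaplace}. Boundedness follows from the mean value inequality.

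\begin{step}
There is a $\theta<1$ such that every bounded $y\in W^{1,2}(S^2,C)$ has an extension $v\in W^{1,2}(B_1,C)$ with $\sup|v|\lesssim\sup|y|$ and $\int_{B_1}|\rd v|^2\leq\theta\int_{S^2}|\rd y|^2$.
\end{step}

We may assume that $\int|\rd y|^2=1$. Set $t:=\int|y|^2$. The extension $|z|^{1/t}y(z/|z|)$ has energy $(t+1)/(t+2)$, so it remains to treat $t\to\infty$.

The harmonic extension $\hat y\colon B_1\to\R^N$ satisfies $\int|\rd\hat y|^2\leq\frac12$ and $\|\rd\hat y\|_{L^3}\lesssim1$. By the Poincar\'e inequality, $\|\hat y-q\|_{L^2}\lesssim1$ for some $q\in C$ with $|q|\to\infty$. Cutting off the nearest point projection outside a conical neighbourhood of $C$ gives a Lipschitz retraction $\Pi\colon\R^N\to C$ which is homogeneous of degree one. It satisfies $|\rd\Pi|\leq1+o(1)$ within distance $|q|^{1/2}$ of $q$. The set on which $|\hat y-q|>|q|^{1/2}$ has measure $o(1)$, and hence carries energy $o(1)$. Therefore $\Pi\circ\hat y$ has energy at most $\frac12+o(1)$.

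\begin{step}
We prove the regularity of $\fI$.
\end{step}

If $v$ agrees with $\fI$ outside $B_r(x)$ and $|v|\lesssim\sup|\fI|$, then \eqref{Eq_FueterEnergy} gives
\[
  \int_{B_r}|\nabla\fI|^2\leq\int_{B_r}|\nabla v|^2+cr^3.
\]
Work in normal coordinates and a local trivialisation, and set $D(r):=\int_{B_r}|\rd\fI|^2$. Taking $v$ from Step~2, we obtain for almost every $r$
\[
  D(r)\leq(\theta+cr)\,rD'(r)+cr^2.
\]
Hence $D(r)\leq cr^{1+2\alpha}$ for some $\alpha>0$, uniformly in $x$. By Morrey's lemma, $\fI\in C^{0,\alpha}$.

Near a point where $\fI\neq0$, in a chart of $C$, \eqref{Eq_Fueter} is a first order elliptic system with continuous coefficients. The $L^p$ estimates and then the Schauder estimates show that $\fI$ is smooth there.
\end{proof}

\end{document}
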